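\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\Dd}{\mathbb{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ind}{ind}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title[Stable self--similar singularities of wave maps]{The stable self--similar singularities\\ of wave maps from $\R^{3+1}$ into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the stable self--similar blow--up profiles of wave maps from $\R^{3+1}$ to $\Sf^n$, with no symmetry assumption. Every smooth profile has an exponentially growing mode which does not come from a symmetry, unless $n=3$ and the profile is equivalent to the explicit one of Shatah and Turok--Spergel. As a consequence, for generic smooth data, every asymptotically self--similar singularity has this profile if $n=3$, and there is no such singularity if $n\neq3$. The proof bounds the number of growing modes from below by the Morse index of the harmonic two--sphere which the profile traces on the light cone. Traces of higher degree in $\Sf^3$ are treated by means of a Dirac equation.
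\end{abstract}

\section{Introduction}
\subsection{Self--similar wave maps}
Let $N$ be a compact Riemannian manifold with curvature tensor $R$, and let $g=\mathrm{diag}(1,-1,-1,-1)$. For a map $U$ from a region of $\R^{3+1}$ to $N$ we write $U_\mu=\partial_\mu U$, and $\nabla$ denotes the pull--back connection. The wave map equation and its linearization read
\[
g^{\mu\nu}\nabla_\mu U_\nu=0,\qquad
\mathcal J V:=g^{\mu\nu}\big(\nabla_\mu\nabla_\nu V+R(V,U_\mu)U_\nu\big)=0 .
\]
Let $B$ be the open unit ball of $\R^3$. A \emph{profile} is a non--constant map $\Phi\in C^\infty(\overline B;N)$ such that
\[
U(t,x)=\Phi\Big(\frac{x}{-t}\Big)
\]
is a wave map in the backward cone $\{t<0,\ |x|\le -t\}$. This solution is smooth up to the boundary of the cone and blows up at its tip. The \emph{trace} of $\Phi$ is the map $\varphi=\Phi|_{\Sf^2}$. Two profiles are \emph{equivalent} if their solutions differ by a Lorentz transformation and an isometry of $N$.

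A \emph{mode} with exponent $\sigma$ is a non--zero section $v$ of $E=\Phi^*TN$, smooth on $\overline B$, such that $(-t)^{-\sigma}v(x/(-t))$ solves $\mathcal JV=0$. Lorentz transformations and isometries of $N$ give modes with $\sigma=0$. Translations give a four--dimensional space of modes with $\sigma=1$, which only move the blow--up point. We call $\Phi$ \emph{unstable} if it has a mode with real exponent $\sigma>0$ which is not a translation mode. If
\[
\kappa(\Phi):=\sum_{\sigma>0}\dim\big(\text{space of modes with exponent }\sigma\big),
\]
then $\Phi$ is unstable exactly when $\kappa(\Phi)\geq5$.

\subsection{Wave maps into $\Sf^3$}
Write $\xi=\rho\omega$ with $\omega\in\Sf^2$. For $N=\Sf^3$ and corotational maps $\Phi=(\sin f(\rho)\,\omega,\cos f(\rho))$, the profile equation is
\begin{equation}\label{eq:ode}
(\rho^2f')'=\frac{\sin 2f}{1-\rho^2},\qquad f(0)=0 .
\end{equation}
In general its solutions have a logarithmic singularity at $\rho=1$. Those with $\sin 2f(1)=0$ are smooth there and hence define profiles. The simplest one is $f=2\arctan\rho$, that is
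\[
\Phi_*(\xi)=\Big(\frac{2\xi}{1+|\xi|^2},\ \frac{1-|\xi|^2}{1+|\xi|^2}\Big).
\]

\section{Background literature and main result}

Wave maps on $\R^{3+1}$ are energy supercritical, and self--similar solutions underlie much of what is known about large data. Chiodaroli and Krieger \cite{CK}, adapting a method of Krieger and Schlag \cite{KS}, started from the singular solutions of \eqref{eq:ode} and built smooth global solutions of infinite critical norm, stable under a class of perturbations. The forward stability of smooth self--similar solutions has since been studied in \cite{BD,SSW}. In the opposite time direction, Shatah \cite{Sh} used a profile to show that smooth solutions can break down, and Turok and Spergel \cite{TS} found the formula for $\Phi_*$. There are infinitely many further profiles, both corotational and with values in higher dimensional spheres \cite{Biz,CST}.

Which of these large solutions are stable, and so can be observed? From numerical experiments in the corotational class, Bizo\'n, Chmaj and Tabor \cite{BCT} conjectured that $\Phi_*$ is the universal profile of generic blow--up. Its stability under corotational perturbations was proved in \cite{Don,DSA,CDX}. More recently, Weissenbacher, Koch and Donninger \cite{WKD} proved its mode stability without symmetry, and Donninger and Moscatelli \cite{DM} its nonlinear stability. Universality also requires that no other profile be stable. Bizo\'n \cite{Biz} showed by Sturm theory that his excited equivariant profiles are unstable. To our knowledge nothing was known for profiles without symmetry. These solve a degenerate elliptic system, and no list of them is available.

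We settle this question for all sphere targets.

\begin{thm}\label{th:main}
Let $\Phi$ be a profile with values in $\Sf^n$. Then either $\Phi$ is unstable, or $n=3$ and $\Phi$ is equivalent to $\Phi_*$.
\end{thm}

Together with \cite{WKD,DM}, this shows that $\Phi_*$ is the only stable self--similar singularity of wave maps from $\R^{3+1}$ into spheres. The conclusion passes to the Cauchy problem. Let $\mathcal X$ be the Baire space of smooth data $(U,\partial_tU)|_{t=0}:\R^3\to TN$, with the topology of local smooth convergence. We say that a solution has an \emph{asymptotically self--similar singularity} at $(T,x_0)$ with profile $\Phi$ if it is smooth in $\{0\le t<T,\ |x-x_0|\le T-t\}$ and, as $t\to T$,
\begin{equation}\label{eq:conv}
\big(U,(T-t)\partial_tU\big)\big(t,x_0+(T-t)\xi\big)\longrightarrow(\Phi,\rho\partial_\rho\Phi)\quad\text{in }H^4\times H^3(B).
\end{equation}

\begin{thm}\label{th:generic}
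Let $N=\Sf^n$. There is a residual set of data in $\mathcal X$ with the following property. If $n=3$, every asymptotically self--similar singularity of the solution has a profile equivalent to $\Phi_*$. If $n\ne3$, the solution has no asymptotically self--similar singularity.
\end{thm}

This is the universality predicted in \cite{BCT}, without symmetry, among asymptotically self--similar singularities. We do not prove that generic singularities are asymptotically self--similar, and this part of the conjecture remains open.

The main mechanism works for every target. The trace of a profile is a harmonic map $\Sf^2\to N$, and we denote its Morse index by $\ind\varphi$.

\begin{thm}\label{th:index}
Every profile with values in a compact manifold satisfies $\kappa(\Phi)\ge\ind\varphi+1$.
\end{thm}

Theorem \ref{th:main} is analogous to the classification of stable shrinkers of mean curvature flow by Colding and Minicozzi \cite{CM}, and to the results on minimizing tangent maps in \cite{SU,BCL}. The difference is that our linearized problem is not self--adjoint. The Hessian of $\Phi$, viewed as a harmonic map of hyperbolic space, has eigenfunctions only for the exponents $\sigma>1$. We use instead a family of weighted forms $Q_\sigma$, $\sigma>0$, which concentrate on the light cone as $\sigma\to0$. This is inspired by the extension problem of conformal geometry \cite{CG}, and by the way boundary operators arise as residues in \cite{GZ}. The use of holomorphic sections as test variations follows an idea of Micallef and Moore \cite{MM}.

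\smallskip
The sections are arranged as follows. Section \ref{sec:ss} introduces the forms $Q_\sigma$ and shows that their negative directions produce modes. Section \ref{sec:cone} computes the limit $\sigma\to0$ and proves Theorem \ref{th:index}. For the target $\Sf^3$ a finer argument is needed: Section \ref{sec:large} treats traces of degree at least two by means of a Dirac equation, and Section \ref{sec:one} treats degree one. Section \ref{sec:gen} shows that unstable profiles do not occur for generic data. Section \ref{sec:end} concludes.

\section{Self--similar solutions}\label{sec:ss}

Put $m=1-\rho^2$. On sections which are homogeneous of degree $-\sigma$, the operator $\nabla_t$ acts at $t=-1$ as $\sigma+\rho\nabla_\rho$. Hence the profile equation is
\begin{equation}\label{eq:profile}
m\nabla_\rho(\rho^2\Phi_\rho)+\tau_\omega(\Phi)=0,
\end{equation}
where $\tau_\omega$ is the tension field in the variable $\omega\in\Sf^2$. Likewise $\mathcal J$ acts as
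\[
L_\sigma v=-\rho^{-2}m^{1-\sigma}\nabla_\rho(\rho^2m^\sigma\nabla_\rho v)-\rho^{-2}\Delta_\omega v+\sigma(\sigma+1)v-\mathcal Rv .
\]
Here $\mathcal Rv=(\delta^{ij}-\xi^i\xi^j)R(v,\partial_i\Phi)\partial_j\Phi$ is a smooth symmetric endomorphism of $E$. The operator $L_\sigma$ has smooth coefficients on $\overline B$ and is elliptic in $B$. Direct computation gives
\begin{equation}\label{eq:shift}
L_\sigma=L_0+2\sigma\rho\nabla_\rho+\sigma(\sigma+1),\qquad L_0(m\eta)=mL_2\eta .
\end{equation}

We begin with some elementary facts; compare \cite{SS}. Recall that a non--constant harmonic map from $\Sf^2$ is a conformal minimal immersion away from finitely many branch points \cite{SaU}.

\begin{lem}\label{l:trace}
The trace $\varphi$ is a non--constant harmonic map. The function $e(\rho)=\int_{\Sf^2}|d_\omega\Phi|^2d\omega$ satisfies $e'(1)=0$. The four translation modes are linearly independent.
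\end{lem}
\begin{proof}
At $\rho=1$, equation \eqref{eq:profile} says that $\tau_\omega(\varphi)=0$. Let $p(\rho)=\int_{\Sf^2}|\Phi_\rho|^2d\omega$. Pairing \eqref{eq:profile} with $\rho^2\Phi_\rho$ gives $m(\rho^4p)'=\rho^2e'$. Thus $e'(1)=0$ and $(m\rho^2p-e)'=-2\rho p$. It follows that $e(1)=2\int_0^1\rho p\,d\rho>0$.

Suppose that $c^\mu U_\mu=0$ with $c\neq0$. If $c$ is timelike or null, then $\Phi$ is constant on all chords through a point of $\overline B$, hence constant. If $c$ is spacelike, we may assume after a Lorentz transformation that $\partial_3\Phi=0$. By conformality $d\varphi$ then vanishes on the circle $\omega_3=0$, which is impossible.
\end{proof}

For $\sigma>0$ let $\Hh_\sigma$ be the space of all $H^1_{loc}(B)$ sections with finite norm
\[
\|v\|_\sigma^2=\int_Bm^{\sigma-1}\big(m|\nabla_\rho v|^2+\rho^{-2}|\nabla_\omega v|^2+|v|^2\big)\,d\xi .
\]
No boundary condition is imposed. On $\Hh_\sigma$ we consider the form
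\[
Q_\sigma(v)=\int_Bm^{\sigma-1}\big(m|\nabla_\rho v|^2+\rho^{-2}|\nabla_\omega v|^2+\sigma(\sigma+1)|v|^2-\ip{\mathcal Rv}{v}\big)\,d\xi .
\]
For smooth sections, $Q_\sigma(v,v')=\int_B m^{\sigma-1}\ip{L_\sigma v}{v'}$. Throughout, ``smooth'' means smooth on $\overline B$. The next lemma also holds, with the same proof, for sections of $\C^2\otimes E$.

\begin{lem}\label{l:reg}
Let $\sigma>0$, and let $M$ be a smooth endomorphism of $E$.
\begin{enumerate}
\item The embedding $\Hh_\sigma\subset L^2(m^{\sigma-1}d\xi)$ is compact.
\item Let $F$ be smooth and $v\in\Hh_\sigma$. If $Q_\sigma(v,v')=\int_B m^{\sigma-1}\ip{F-Mv}{v'}$ for all $v'\in\Hh_\sigma$, then $v$ is smooth and $(L_\sigma+M)v=F$.
\item If $L_\sigma+M$ is injective on smooth sections, then it is bijective.
\end{enumerate}
\end{lem}
\begin{proof}
Trivialize $E$ by parallel transport along rays, so that $\nabla_\rho=\partial_\rho$, and put $y=1-\rho$. For $y\le 1/2$ the Cauchy--Schwarz inequality gives
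\[
\|v(\rho,\cdot)\|^2_{L^2(\Sf^2)}\le C\|v\|_\sigma^2\Big(1+\int_y^1s^{-\sigma}ds\Big).
\]
Therefore
\begin{equation}\label{eq:tail}
\int_{\{y<\varepsilon\}}m^{\sigma-1}|v|^2\le o(1)\|v\|_\sigma^2\qquad(\varepsilon\to0),
\end{equation}
locally uniformly in $\sigma>0$. With Rellich's theorem this proves (1).

In (2), interior regularity is standard. Rotations preserve the weight and the principal part of $Q_\sigma$, and the remaining coefficients are smooth. Taking difference quotients along rotations repeatedly, we find that all angular derivatives of $v$ lie in $\Hh_\sigma$. Set
\[
G=-\rho^{-2}\Delta_\omega v+(\sigma(\sigma+1)-\mathcal R+M)v-F .
\]
Since the test sections need not vanish at $\rho=1$, the weak formulation yields
\begin{equation}\label{eq:radial}
\partial_\rho v=-\rho^{-2}m^{-\sigma}\int_\rho^1s^2(1-s^2)^{\sigma-1}G(s)\,ds .
\end{equation}
We estimate this in $H^j(\Sf^2)$, for all $j$ simultaneously. By Cauchy--Schwarz, $\partial_\rho v=O(y^{-\sigma/2})$. Moreover, if $v=O(y^{-\beta})$ with $0\le\beta<\sigma$, then $\partial_\rho v=O(y^{-\beta})$. After finitely many steps $v$ is therefore bounded, and then continuous up to $y=0$. Substituting $1-s=\theta y$ turns \eqref{eq:radial} into
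\[
\partial_\rho v=\int_0^1\theta^{\sigma-1}b(\theta,y)\,G(1-\theta y)\,d\theta
\]
with $b$ smooth. So $G\in C^l$ implies $v\in C^{l+1}$, and (2) follows by induction.

Finally, (3) follows from (1), (2) and the Fredholm alternative.
\end{proof}

\begin{lem}\label{l:count}
If $Q_\sigma$ is negative definite on a space of dimension $l$ for some $\sigma>0$, then $\kappa(\Phi)\ge l$. If $\Phi$ has no mode with real exponent $\sigma>1$, then $Q_1\ge0$, and $Q_\sigma>0$ for all $\sigma>1$.
\end{lem}
\begin{proof}
Let $\mu_1(\sigma)\le\mu_2(\sigma)\le\dots$ be the eigenvalues of $Q_\sigma$ relative to $L^2(m^{\sigma-1}d\xi)$. We claim that they are continuous in $\sigma>0$.

The eigensections are smooth by Lemma \ref{l:reg}. Using them as test sections for nearby $\sigma$ gives upper semicontinuity. Conversely, let $\sigma_i\to\sigma$, and take the first $j$ orthonormal eigensections of $Q_{\sigma_i}$. Their $\Hh_{\sigma_i}$ norms are bounded, so a subsequence converges weakly in $H^1_{loc}$. By \eqref{eq:tail}, the limits are orthonormal and the terms of order zero converge. The gradient terms are lower semicontinuous. The min--max principle gives $\mu_j(\sigma)\le\liminf\mu_j(\sigma_i)$, and the claim is proved.

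All $\mu_j(\sigma)$ are positive once $\sigma(\sigma+1)>\sup|\mathcal R|$. So each $\mu_j$ which is negative somewhere vanishes at a larger value of $\sigma$. If $r$ of them vanish at the same $\sigma$, then $L_\sigma$ has $r$ independent smooth null sections. Both assertions follow.
\end{proof}

\section{Growing modes from the light cone}\label{sec:cone}

On $\rho=1$ the operator $L_0$ contains no radial derivatives and reduces to the Jacobi operator of $\varphi$. Let $I$ be its quadratic form, that is, the second variation of the energy of $\varphi$. For smooth functions $u$ we have $\sigma\int_Bm^{\sigma-1}u\to\frac12\int_{\Sf^2}u$ as $\sigma\to0$. Hence, for smooth $v$ and $v'$,
\begin{equation}\label{eq:pole}
2\sigma Q_\sigma(v,v')\longrightarrow I\big(v|_{\Sf^2},v'|_{\Sf^2}\big).
\end{equation}
If the trace of $v$ is a Jacobi field, then $L_0v=O(m)$. In that case \eqref{eq:shift} shows that $Q_\sigma(v,v')$ itself converges, with limit
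\begin{equation}\label{eq:Gamma}
\Gamma(v,v')=\int_Bm^{-1}\ip{L_0v}{v'}+\int_{\Sf^2}\ip{\nabla_\rho v+\tfrac12v}{v'} .
\end{equation}
We write $\Gamma(v)=\Gamma(v,v)$.

\begin{prop}\label{p:add}
Suppose that $\Gamma$ is negative definite on an $l$--dimensional space of smooth sections whose traces are Jacobi fields. Then $\kappa(\Phi)\ge\ind\varphi+l$.
\end{prop}
\begin{proof}
Call this space $V_0$. Take a space of dimension $\ind\varphi$ on which $I$ is negative definite, and extend it linearly to a space $V_-$ of smooth sections. By \eqref{eq:pole} and \eqref{eq:Gamma}, for $v_-\in V_-$, $v_0\in V_0$ and small $\sigma$,
\[
Q_\sigma(v_-+v_0)\le-\frac c\sigma|v_-|^2+C|v_-||v_0|-c|v_0|^2 .
\]
The right--hand side is negative definite for small $\sigma$, and Lemma \ref{l:count} applies.
\end{proof}

The Lorentz boosts give the solutions $K_j=\partial_j\Phi-\xi_j\,\rho\Phi_\rho$ of $L_0K_j=0$.

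\begin{lem}\label{l:boost}
We have $\sum_{j=1}^3\Gamma(K_j)=-\frac12\int_{\Sf^2}|d\varphi|^2<0$.
\end{lem}
\begin{proof}
Since $\sum_j|K_j|^2=m^2|\Phi_\rho|^2+\rho^{-2}|d_\omega\Phi|^2$, formula \eqref{eq:Gamma} gives
\[
\sum_j\Gamma(K_j)=\frac12(\partial_\rho+1)\big(\rho^{-2}e\big)\Big|_{\rho=1}=\frac12\big(e'(1)-e(1)\big).
\]
We conclude by Lemma \ref{l:trace}.
\end{proof}

Proposition \ref{p:add}, applied to a boost with $\Gamma(K_j)<0$, proves Theorem \ref{th:index}.

A mode with $\sigma>1$ already makes $\Phi$ unstable. For the rest of the classification we may thus assume that
\begin{equation}\label{eq:A}
\Phi\text{ has no mode with real exponent }\sigma>1 .
\end{equation}

\begin{lem}\label{l:ext}
Assume \eqref{eq:A}. Every Jacobi field $X$ along $\varphi$ is the trace of exactly one smooth solution $\widetilde X$ of $L_0\widetilde X=0$. The quadratic form $\gamma(X):=\Gamma(\widetilde X)$ satisfies $\gamma(X)\le\Gamma(v)$ for every smooth extension $v$ of $X$.
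\end{lem}
\begin{proof}
By Lemmas \ref{l:reg} and \ref{l:count}, $L_2$ is bijective on smooth sections and $Q_2>0$. The smooth sections with zero trace are those of the form $m\eta$ with $\eta$ smooth, so uniqueness follows from \eqref{eq:shift}. Given an extension $v$, solve $L_2\eta=m^{-1}L_0v$ and put $\widetilde X=v-m\eta$. By \eqref{eq:Gamma}, $\Gamma(\widetilde X,m\eta)=0$ and $\Gamma(m\eta)=Q_2(\eta)\ge0$.
\end{proof}

\section{Traces of large degree}\label{sec:large}

In this section $N=\Sf^3$, and $\varphi$ is a holomorphic map of degree $k\ge1$ onto an equator. The domain $\Sf^2$ is oriented by its outer normal. Let $\J$ be the complex structure of the equator. Let $\mathcal K$ be the space of sections $X$ of $\varphi^*T\Sf^2$ for which $X-i\J X$ is a holomorphic section of
\[
\mathcal L=\varphi^*T^{1,0}\Sf^2 .
\]
As $\mathcal L$ has degree $2k$, the space $\mathcal K$ has real dimension $4k+2$. It is the tangent space to the rational maps of degree $k$, so it consists of Jacobi fields. It contains the six--dimensional $\J$--invariant subspace
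\[
\mathcal S=\{d\varphi(Z):\ Z\text{ a conformal Killing field of }\Sf^2\},
\]
which consists of the traces of the Lorentz modes.

We shall show that $\gamma$ has many negative directions on $\mathcal K$. The test sections are components of solutions to a Dirac equation along $U$.

Let $s_1,s_2,s_3$ be the Pauli matrices. We write $s(p)=\sum p_js_j$, $s^\mu=(1,s_j)$ and $\bar s^\mu=(1,-s_j)$, so that
\[
\bar s^\mu s^\nu+\bar s^\nu s^\mu=s^\mu\bar s^\nu+s^\nu\bar s^\mu=2g^{\mu\nu}.
\]
On sections of $\C^2\otimes E$ we consider the operators $\mathcal D^\pm=\nabla_t\pm s_j\nabla_j$. On sections of degree $-\sigma$ they act at $t=-1$ as
\[
D^\pm_\sigma=\sigma+\rho\nabla_\rho\pm s_j\nabla_j .
\]
The matrices $H_\pm=1\pm s(\xi)$ are positive definite in $B$, and $H_+H_-=m$. All forms are extended to complex sections as Hermitian forms. Finally we define
\[
A\epsilon=\bar s^\mu\epsilon\otimes U_\mu,\qquad A'\psi=-s^\nu\ip{U_\nu}{\psi},\qquad \Lambda=-g^{\mu\nu}\ip{U_\mu}{U_\nu},
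\]
where $\epsilon\in\C^2$ and $\ip{U_\nu}{\psi}\in\C^2$ is the contraction in $E$. For constant $\epsilon$, the wave map equation gives $\mathcal D^+A\epsilon=0$. Solutions of this kind are familiar from Dirac--harmonic maps \cite{JMZ}.

\begin{lem}\label{l:weitz}
Let $D_1^+\psi=0$, and put $\zeta=(\Lambda-AA')\psi$. Then
\[L_1\psi=-\zeta,\qquad L_0(H_+\psi)=-H_+\zeta,\qquad \ip{H_+\zeta}{\psi}\ge0 .
\]
In $B$, equality in the last relation holds only where $\zeta=0$.
\end{lem}
\begin{proof}
Extend $\psi$ homogeneously with degree $-1$. For a sphere target,
\[
[\nabla_\mu,\nabla_\nu]\psi=U_\mu\ip{U_\nu}{\psi}-U_\nu\ip{U_\mu}{\psi}.
\]
With $\Box=g^{\mu\nu}\nabla_\mu\nabla_\nu$ we therefore have
\[
\mathcal D^-\mathcal D^+=\Box+(\bar s^\mu s^\nu-g^{\mu\nu})U_\mu\ip{U_\nu}{\cdot},\qquad
\mathcal J=\Box-\Lambda-g^{\mu\nu}U_\mu\ip{U_\nu}{\cdot}.
\]
So $\mathcal D^-\mathcal D^+=\mathcal J+\Lambda-AA'$, which gives the first identity. The second follows from
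\[
\mathcal J\big((-t+s(x))\psi\big)=(-t+s(x))\mathcal J\psi-2\mathcal D^+\psi .
\]
At $t=-1$ we have $U_0=\xi\cdot\partial\Phi$. For every $p\in\R^3$,
\begin{equation}\label{eq:alg}
H_+\big(\xi\cdot p-s(p)\big)=-\big(\xi\cdot p+s(p)\big)H_-=-s\big(p-(\xi\cdot p)\xi\big)-i\,s(\xi\times p).
\end{equation}
The first equality shows that $H_+A=(A')^*H_-$. Hence $AA'$ is self--adjoint for the scalar product $\ip{H_+\cdot}{\cdot}$. Since $A'A=\Lambda$, the operator $AA'/\Lambda$ is an orthogonal projection wherever $\Lambda>0$. At the remaining points of $B$ we have $d\Phi=0$, and so $\zeta=0$.
\end{proof}

We next describe the equation on the light cone. On $\Sf^2$ we split $\C^2=S^+\oplus S^-$ according to the eigenvalues $\pm1$ of $s(\omega)$, and we write $\psi=\psi_++\psi_-$. For an oriented orthonormal tangent frame $e_1,e_2$, let
\[
\Dd=s(e_1)\nabla_{e_1}+s(e_2)\nabla_{e_2}-s(\omega).
\]
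This operator is skew--adjoint and anticommutes with $s(\omega)$, so it interchanges $S^+\otimes E$ and $S^-\otimes E$. The bundle $S^+$ is the tautological holomorphic line bundle. For sections $\chi$ of $S^+\otimes E$ we have
\[
\Dd\chi=s(e_1)(\nabla_{e_1}+i\nabla_{e_2})\chi ,
\]
so that $\Dd\chi=0$ if and only if $\chi$ is holomorphic. By definition,
\begin{equation}\label{eq:bdry}
D_1^+\psi=(1+s(\omega))(\nabla_\rho\psi+\psi)+\Dd\psi\qquad\text{on }\Sf^2 .
\end{equation}

\begin{lem}\label{l:dirac}
For every holomorphic section $\chi$ of $S^+\otimes E$ over $\Sf^2$ there is a smooth solution of $D_1^+\psi=0$ with $H_+\psi=\chi$ on $\Sf^2$.
\end{lem}
\begin{proof}
We first show that $D_2^-$ is onto on smooth sections. Integration by parts gives
\[
\Re\int_B\ip{D_\sigma^\pm\eta}{\eta}=\Big(\sigma-\frac32\Big)\int_B|\eta|^2+\frac12\int_{\Sf^2}\ip{(1\pm s(\omega))\eta}{\eta}.
\]
So $D_2^-$ and $D_3^+$ are injective. The composition $D_3^+D_2^-$ has the form $L_2+M$, and is therefore bijective by Lemma \ref{l:reg}. Given $G$, the solution of $D_3^+D_2^-\eta=D_3^+G$ satisfies $D_2^-\eta=G$.

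Now let $\psi^0$ be a smooth extension of $\chi/2$, and let $F=D_1^+\psi^0$. By \eqref{eq:bdry}, $F_-=\Dd\chi/2=0$ on $\Sf^2$. Hence $G=m^{-1}H_-F$ is smooth, and $F=H_+G$. For any section $\eta$,
\[
\mathcal D^+\big((-t-s(x))\eta\big)=-2(2+t\nabla_t+x\cdot\nabla)\eta+(t-s(x))\mathcal D^-\eta .
\]
In degree $-2$ this says that $D_1^+(H_-\eta)=-H_+D_2^-\eta$. We solve $D_2^-\eta=G$ and take $\psi=\psi^0+H_-\eta$.
\end{proof}

The following inequality is the key step.

\begin{prop}\label{p:levi}
Assume \eqref{eq:A}. Then $\gamma(X)+\gamma(\J X)\le0$ for all $X\in\mathcal K$, and equality implies $X\in\mathcal S$.
\end{prop}
\begin{proof}
The holomorphic section $h=X-i\J X$ of $\mathcal L$ has a zero, say at $-\nu\in\Sf^2$. Choose an orthonormal basis $o,o'$ of $\C^2$ with $oo^*=\frac12(1+s(\nu))$. The holomorphic bundle map $o^*:S^+\to\C$ vanishes only at $-\nu$, and there to first order. Hence $h=o^*\chi$ for a holomorphic section $\chi$ of $S^+\otimes\mathcal L$. Let $\psi$ be given by Lemma \ref{l:dirac}, and put
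\[
v=o^*H_+\psi,\qquad w=(o')^*\psi .
\]
The trace of $v$ is $h$, so Lemma \ref{l:ext} gives $\gamma(X)+\gamma(\J X)\le\Gamma(v)$.

\smallskip
\emph{The boundary term of $\Gamma(v)$.} On $\Sf^2$ we have $\chi=2\psi_+$ and $\Dd\psi_+=0$. By \eqref{eq:bdry},
\[
\nabla_\rho(H_+\psi)+\tfrac12\chi=-(1+\Dd)\psi_- .
\]
The boundary term in \eqref{eq:Gamma} thus equals $-\int_{\Sf^2}\ip{\psi_-}{(1-\Dd)(oo^*\chi)}$. Let $\nu^T$ be the gradient of $\nu\cdot\omega$ on $\Sf^2$. Then
\[
(oo^*\chi)_+=\tfrac12(1+\nu\cdot\omega)\chi,\qquad (oo^*\chi)_-=\tfrac12s(\nu^T)\chi=\Dd\big((oo^*\chi)_+\big).
\]
So $(1-\Dd)(oo^*\chi)$ has no component in $S^-\otimes E$, and the boundary term vanishes.

\smallskip
\emph{The interior term.} Writing $H_+$ in the basis $o,o'$ and using $\det H_+=m$, we find
\[
m\,o'(o')^*+H_+oo^*H_+=(1+\nu\cdot\xi)H_+ .
\]
Together with Lemma \ref{l:weitz} this gives
\begin{equation}\label{eq:key}
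\Gamma(v)+Q_1(w)=-\int_B\frac{1+\nu\cdot\xi}{m}\,\ip{H_+\zeta}{\psi}\,d\xi\le0 .
\end{equation}
Since $Q_1\ge0$ by Lemma \ref{l:count}, we obtain $\Gamma(v)\le0$.

\smallskip
\emph{The case of equality.} Here \eqref{eq:key} forces $\zeta\equiv0$. The image of $\Phi$ contains one of the two open hemispheres, since otherwise $\varphi$ would be null--homotopic in the equator. By Sard's theorem, $d\Phi$ has rank three on some small ball. On the cone over that ball we have $\psi=A\epsilon$, where $\epsilon=A'\psi/\Lambda$ is homogeneous of degree zero.

Put $q_\nu=\partial_\nu\epsilon$. The equation $\mathcal D^+\psi=0$ becomes $s^\nu\bar s^\mu q_\nu\otimes U_\mu=0$. As the rank is three, $s^\nu\bar s^\mu p_\mu q_\nu=0$ for every covector $p$ which annihilates the position vector. With $z=\bar s^\nu q_\nu$, this reads
\[
2g^{\mu\nu}p_\mu q_\nu=s^\mu p_\mu\,z .
\]
Let $p^1,p^2,p^3$ be a basis of these covectors with $g(p^a,p^b)=-\delta^{ab}$. By homogeneity $q$ annihilates the position vector as well, so
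\[
q_\nu=-\frac12\sum_ap^a_\nu\,s^\mu p^a_\mu\,z .
\]
Multiplying by $\bar s^\nu$ gives $z=\frac32z$. Hence $q=0$, and $\epsilon$ is a constant $\epsilon_0$.

In $B$ the map $\Phi$ is real analytic and $D_1^+$ is elliptic. Therefore $\psi=A\epsilon_0$ everywhere. By the last expression in \eqref{eq:alg}, $v$ is a complex linear combination of the boost modes $K_j$ and the rotation modes $(\xi\times\partial)_j\Phi$. Thus $X=\Re h\in\mathcal S$.
\end{proof}

\begin{cor}\label{c:large}
If $k\ge2$, then $\Phi$ is unstable.
\end{cor}
\begin{proof}
We may assume \eqref{eq:A}. Let $l$ be the negative index of $\gamma$ on $\mathcal K$, and let $P\subset\mathcal K$ be a subspace of codimension $l$ on which $\gamma\ge0$. By Proposition \ref{p:levi}, the complex subspace $P\cap\J P$ is contained in $\mathcal S$, and $\gamma$ vanishes on it. By Lemma \ref{l:boost}, $\gamma$ does not vanish on all of $\mathcal S$. Consequently
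\[
4k+2-2l\le\dim(P\cap\J P)\le4,\qquad\text{so that}\quad l\ge2k-1\ge3 .
\]

Next we show that $\ind\varphi\ge2$. On variations normal to the equator,
\[
I(u)=\int_{\Sf^2}|\nabla u|^2-|d\varphi|^2u^2,\qquad\text{and}\qquad \int_{\Sf^2}|d\varphi|^2=8\pi k .
\]
In particular $I(1)<0$. By Hersch's lemma \cite{Her}, there is a M\"obius map $u=(u_1,u_2,u_3):\Sf^2\to\Sf^2$ with $\int|d\varphi|^2u=0$. Then $I(1,u_j)=0$ for all $j$, while $\sum_jI(u_j)=8\pi(1-k)<0$. So $I$ is negative definite on the span of $1$ and some $u_j$.

Proposition \ref{p:add} now gives $\kappa(\Phi)\ge2+3=5$.
\end{proof}

\section{Traces of degree one}\label{sec:one}

\begin{prop}\label{p:one}
Let $N=\Sf^3$, let $\varphi$ be a conformal diffeomorphism onto an equator, and assume \eqref{eq:A}. Then $\Phi$ is equivalent to $\Phi_*$.
\end{prop}
\begin{proof}
Lorentz transformations preserve \eqref{eq:A} and induce all M\"obius maps of $\Sf^2$. We may thus assume that $\varphi(\omega)=(\omega,0)$. For $\Omega\in\mathfrak{so}(3)\subset\mathfrak{so}(4)$, the section $d\Phi(\Omega\xi)-\Omega\Phi$ is annihilated by $L_0$ and has zero trace. By Lemma \ref{l:ext} it vanishes. So $\Phi$ is corotational. After a reflection in the equator it is given by a solution $f$ of \eqref{eq:ode} with $\sin f(1)=1$.

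The function $\frac12m\rho^2f'^2-\sin^2f$ vanishes at $\rho=0$ and has derivative $-\rho f'^2$. Since $f$ is not constant, it follows that $|f|<\pi$. Hence $f(1)=\pi/2$.

The next step is the Sturm argument of \cite{Biz}. Suppose that $f'(\rho_0)=0$ with $0<\rho_0<1$. Let $v$ be the time translation mode $\rho\Phi_\rho$, replaced by zero for $\rho>\rho_0$. Then $v\in\Hh_1$ and $Q_1(v)=0$. As $Q_1\ge0$, the section $v$ is a weak solution of $L_1v=0$, hence smooth. So $f''(\rho_0)=0$, and \eqref{eq:ode} gives $\sin2f(\rho_0)=0$. This makes $f$ constant, a contradiction. Therefore $f$ increases strictly from $0$ to $\pi/2$.

We finish with the uniqueness argument of Brezis and Oswald \cite{BO}. The functions $h_1=\frac\pi2-f$ and $h_2=\frac\pi2-2\arctan\rho$ are positive on $[0,1)$ and solve $(\rho^2h')'=-m^{-1}\sin2h$. In particular their zeros at $\rho=1$ are simple. Multiply the two equations by $(h_1^2-h_2^2)/h_1$ and $(h_2^2-h_1^2)/h_2$ respectively, add, and integrate. This gives
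\[
\int_0^1\rho^2(h_1^2+h_2^2)\Big(\frac{h_1'}{h_1}-\frac{h_2'}{h_2}\Big)^2d\rho
=\int_0^1\Big(\frac{\sin2h_1}{h_1}-\frac{\sin2h_2}{h_2}\Big)\frac{h_1^2-h_2^2}{m}\,d\rho .
\]
The right--hand side is not positive, because $\sin(2h)/h$ decreases on $(0,\pi/2]$. So $h_1/h_2$ is constant, and it equals $1$ at $\rho=0$.
\end{proof}

\section{From a growing mode to generic data}\label{sec:gen}

An unstable profile has at least five growing directions, and moving the blow--up point can compensate for only four of them. We now make this count precise.

\begin{prop}\label{p:meagre}
Let $N$ be compact. The data in $\mathcal X$ whose solution has an asymptotically self--similar singularity with an unstable profile form a meagre set.
\end{prop}
\begin{proof}
\emph{The dynamics near a profile.} Let $\mathcal M$ be the separable Hilbert manifold of data $(U,\partial_tU)$ of class $H^4\times H^3(B)$. Let $\mathcal G$ be the map which solves the equation in the cone from $t=-1$ to $t=-\frac12$ and rescales the result to $B$. An unstable profile $\Phi$ gives a fixed point $z_\Phi=(\Phi,\rho\Phi_\rho)$. By the local theory for semilinear wave equations, $\mathcal G$ is smooth near $z_\Phi$. A mode with exponent $\sigma$ gives an eigenvector of $\mathcal T=D\mathcal G(z_\Phi)$ with eigenvalue $2^\sigma$.

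Commute $\mathcal JV=0$ with three spatial covariant derivatives. The commutators and the curvature term involve at most three derivatives of $V$. The energy inequality in the cone, followed by rescaling, therefore gives
\[
\|\mathcal T^jz\|_{H^4\times H^3}\le C\,2^{-5j/2}\|z\|_{H^4\times H^3}+C_j\|z\|_{H^3\times H^2}
\]
with $C$ independent of $j$. The embedding into the weaker space is compact. By Hennion's theorem \cite{Hen}, the essential spectral radius of $\mathcal T$ is at most $2^{-5/2}$. Hence the spectrum in $\{|\lambda|>1\}$ consists of eigenvalues of finite total multiplicity $d$, and $d\ge\kappa(\Phi)\ge5$.

We apply the center--stable manifold theorem for maps (\cite[Theorem 5.1]{HPS}, after a cut--off). For a smooth map whose differential at a fixed point has such a spectrum, it states that all forward orbits staying close to the fixed point lie on a $C^1$ submanifold of codimension $d$. Thus there are open neighborhoods $\mathcal N'\subset\mathcal N$ of $z_\Phi$ and a $C^1$ submersion $G:\mathcal N\to\R^d$ which vanishes on every forward orbit contained in $\mathcal N'$. By separability, countably many such sets $\mathcal N_i'$ cover all unstable profiles.

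\smallskip
\emph{Reduction to closed sets.} Fix a rational $t_1>0$. For $u\in\mathcal X$ and $a=(T,x_0)$ with $T>t_1$, let $\Sigma(u,a)\in\mathcal M$ be the left--hand side of \eqref{eq:conv} at $t=t_1$. It is defined whenever the solution is smooth on the closed cone truncated at $t_1$. This is an open condition on $(u,a)$. The map $\Sigma$ is continuous, and it is smooth along smooth finite--dimensional families.

Suppose that \eqref{eq:conv} holds with an unstable profile. Then, for some $i$ and $t_1$, the pair $(u,a)$ belongs to $\{G_i\circ\Sigma=0\}$. This set is locally closed in a metrizable space. It is therefore a countable union of closed sets $Z$, on each of which $a$ is bounded. The projection of such a $Z$ to $\mathcal X$ is closed, and it remains to show that it has empty interior.

\smallskip
\emph{Counting dimensions.} Let $u$ belong to this projection, and let $K=\{a:(u,a)\in Z\}$, a compact set. For $a\in K$, the range of $D_u\Sigma(u,a)$ contains all smooth tangent vectors. Indeed, extend the solution from the truncated cone to a smooth map $[0,t_1]\times\R^3\to N$, extend the tangent vector to $\R^3$, and solve $\mathcal JV=0$ backwards in time. Thus $D_u(G_i\circ\Sigma)$ is onto.

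By compactness there is a smooth family $u_\theta$, $\theta\in\R^q$, with $u_0=u$, such that $(\theta,a)\mapsto G_i(\Sigma(u_\theta,a))$ is a submersion near $\{0\}\times K$. Its zero set there is a $C^1$ manifold of dimension $q+4-d<q$. The projection of this manifold to $\R^q$ has measure zero. Since $Z$ is closed, for small $\theta$ every point $(u_\theta,a)\in Z$ has $a$ close to $K$. So $u_\theta$ lies outside the projection of $Z$ for almost every small $\theta$.
\end{proof}

\section{Proof of the main result}\label{sec:end}

Let $\Phi$ be a profile with values in $\Sf^n$ which is not unstable. Then \eqref{eq:A} holds, and $\ind\varphi\le3$ by Theorem \ref{th:index}. As $\varphi$ is conformal and non--constant, $n\ge2$.

We first show that $\varphi$ takes values in a great two--sphere, using the conformal variations of Simons \cite{Sim} and El Soufi \cite{El}. We may assume that $n\ge3$. For $c\in\R^{n+1}$ let $Y_c=c-\ip c\varphi\varphi$. Denote by $c^T$ and $c^\perp$ its components tangent and normal to the surface. Since $-\Delta\varphi=|d\varphi|^2\varphi$ and $\varphi$ is conformal,
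\[
I(Y_c)=\int_{\Sf^2}2|\ip c{d\varphi}|^2-|d\varphi|^2|Y_c|^2=-\int_{\Sf^2}|d\varphi|^2|c^\perp|^2 .
\]
As $\ind\varphi<n+1$, there is $c\ne0$ with $c^\perp\equiv0$. Differentiating $c=\ip c\varphi\varphi+c^T$, we see that the second fundamental form annihilates $c^T$. Being trace free, it vanishes wherever $c^T\ne0$. This set is dense, because $\varphi$ is not locally constant. So $\varphi$ is totally geodesic, and it takes values in a great sphere $\Sf^2\subset\R^3\subset\R^{n+1}$.

With a suitable orientation of that sphere, $\varphi$ is holomorphic of some degree $k\ge1$. It is not null--homotopic there, so $\Phi$ does not take all its values in $\R^3$. In particular $n\ge3$.

Suppose that $n\ge4$. Then there is $\Omega\in\mathfrak{so}(n+1)$ which vanishes on $\R^3$ and satisfies $\Omega\Phi\not\equiv0$. The section $\Omega\Phi$ is annihilated by $L_0$ and has zero trace. By \eqref{eq:shift}, $m^{-1}\Omega\Phi$ is a mode with exponent $2$, which contradicts \eqref{eq:A}.

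Hence $n=3$. Corollary \ref{c:large} gives $k=1$, and by Proposition \ref{p:one} the profile $\Phi$ is equivalent to $\Phi_*$. This proves Theorem \ref{th:main}. Theorem \ref{th:generic} follows from it and Proposition \ref{p:meagre}.\qed

\end{document}
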